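\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Li}{\Lambda_{\rm int}}
\newcommand{\Le}{\Lambda_{\rm ext}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
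\title{\Large\textbf{A flat band for the Dirichlet Laplacian\\ in a smooth periodic waveguide}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We construct a connected periodic waveguide in $\Real^3$, with bounded cross-section and $C^\infty$ boundary, whose Dirichlet Laplacian has an eigenvalue. The absolute continuity of the spectrum, known for planar waveguides, straight cylinders and the low energies of thin curved tubes, thus fails in three dimensions, although the metric is Euclidean and there is no potential. The eigenfunction decays double exponentially. The waveguide is a small deformation of a domain of revolution. The deformation converts the wave to ever higher frequencies and is found by a fixed point argument that uses the second variation of the scattering matrix.
\begin{itemize}
\item[\textbf{MSC\,2020:}] Primary 35P05; Secondary 35J05, 35B60, 81Q37.
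\item[\textbf{Keywords:}] Dirichlet Laplacian, tubes, periodic waveguides, absolute continuity, flat bands.
\end{itemize}
\end{abstract}

\section{Introduction}

By a \emph{periodic waveguide} we mean a connected open set $\Omega\subset\Real^d$ with smooth boundary which lies within bounded distance of the $z$-axis and is invariant under a translation along it. We study the problem
\begin{equation}\label{problem}
 -\Delta u=\lambda u\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega .
\end{equation}
By Floquet theory, the Dirichlet Laplacian $-\Delta_D^\Omega$ has purely absolutely continuous spectrum unless (\ref{problem}) has a non-zero solution in $H^1_0(\Omega)$. Such a solution exists exactly when one of the band functions is constant (\emph{cf.}~\cite{Kuchment}). The following statement is the waveguide form of the absolute continuity conjecture for periodic elliptic operators.

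\begin{Conjecture}\label{Conj}
The spectrum of $-\Delta_D^\Omega$ is purely absolutely continuous for every periodic waveguide $\Omega$.
\end{Conjecture}

The best understood waveguides are thin tubes about a curve of curvature $\varkappa$. Building on \cite{ES,DE}, Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{FK} showed that the low eigenvalues, eigenfunctions and nodal sets of a bounded thin tube are governed by the operator $-d^2/ds^2-\varkappa^2/4$. The nodal conjecture behind their paper has since been disproved for simply-connected domains in $d\ge3$ \cite{Kennedy}, and proofs have appeared for simply-connected planar domains \cite{CLZ} and for convex domains \cite{Sun}. We take up the other question raised by their analysis: how much of the one-dimensional picture survives outside the thin limit? For a periodic curve the comparison operator is a Hill operator, which has no eigenvalues. Bentosela, Duclos and Exner \cite{BDE} used this to prove absolute continuity at the bottom of the spectrum of thin periodic tubes.

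Without a restriction on the energy, Conjecture~\ref{Conj} was proved for planar strips by Sobolev and Walthoe \cite{SW} and by Shargorodsky and Sobolev \cite{SS}, who combine Thomas's method \cite{Thomas} with conformal and quasiconformal maps. For $d\ge3$ absolute continuity is known for straight cylinders with a periodic potential (\emph{cf.}~\cite{FiKa}) and for waveguides with a reflection symmetry \cite{Friedlander}. For periodic operators in the whole space it has recently been proved for generic leading coefficients \cite{Generic}.

The examples in the opposite direction rely on the freedom to choose coefficients. Filonov \cite{Filonov} found a periodic operator with H\"older coefficients and a compactly supported eigenfunction. Krymskii, Logunov and Pagano \cite{KLP} constructed double exponentially decaying eigenfunctions on a cylinder, for $C^1$ coefficients which are not periodic along it. In (\ref{problem}) there is no such freedom: solutions are analytic, and only the boundary can be chosen.

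The purpose of this paper is to show that Conjecture~\ref{Conj} is false for $d=3$, the lowest dimension in which it can fail.

We borrow several ideas. Switching repeatedly to faster decaying solutions goes back to Pli\'s and Miller, and doing so by means of anisotropy is the method of \cite{KLP}, where the earlier work is reviewed. Tuning a wall so as to cancel finitely many outgoing waves is Nazarov's way of producing embedded eigenvalues \cite{Nazarov}. We also use quantitative Runge approximation by duality, as in \cite{RS}, and the quadratic effect of a fast corrugation, as in Nash's work on isometric embeddings. The new difficulty is that one and the same piece of boundary must perform all of the infinitely many switches, for both ends of the waveguide.

Section~\ref{Sec.results} states the result and outlines the proof. Section~\ref{Sec.block} treats scattering in one building block, Section~\ref{Sec.ring} the deformed part of its boundary, and Section~\ref{Sec.control} the control of outgoing waves. The waveguide is assembled in Section~\ref{Sec.global}.

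\section{Main results and ideas}\label{Sec.results}

\subsection{The theorem}

\begin{Theorem}\label{Thm}
There exist a periodic waveguide $\Omega\subset\Real^3$ with $C^\infty$ boundary, a number $\lambda>0$ and a non-zero real function $u\in H^1_0(\Omega)\cap C^\infty(\overline\Omega)$ solving (\ref{problem}). For some $C,\gamma>0$ one has $|u|\le C\exp(-e^{\gamma|z|})$. The waveguide is obtained from a domain of revolution by a small deformation of finitely many boundary tori in each period.
\end{Theorem}

A finite-dimensional eigenspace would contain an eigenvector of the translation, and such a function cannot be square integrable. Taking products, we therefore obtain

\begin{Corollary}
Conjecture~\ref{Conj} fails for $d=3$, and $\lambda$ is an eigenvalue of infinite multiplicity. For every $d>3$, the Dirichlet Laplacian in the periodic Lipschitz domain $\Omega\times(0,1)^{d-3}$ has an eigenvalue.
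\end{Corollary}

\begin{Remark}[Scope]
The cross-section of $\Omega$ varies, and its boundary is disconnected. We do not decide the conjecture in the narrower class of tubes of constant cross-section about a periodic curve.
\end{Remark}

\subsection{The ideas}

The waveguide alternates between long round pipes of radius $1$ and long annular channels of large radius $R$. All modes are evanescent in both. A mode with angular harmonic $m$ decays at rate at least $|m|$ in a pipe, but possibly only at rate $|m|/R$ in a channel. Each junction contains a ring-shaped obstacle, which is deformed so that the slow modes leaving the junction have exactly prescribed amplitudes. In this way the decay rate is multiplied by a fixed factor after every two junctions. The period is long, so that successive uses of one ring occur at widely separated frequencies.

The proof has five steps:
\smallskip\\
1.~Runge approximation in a junction, with exponents independent of $R$;\\
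2.~Construction of incoming waves whose normal derivative on an already deformed ring is $1$ or $\cos M\theta$, up to a very small error;\\
3.~Simultaneous control of the right-going and the left-going wave;\\
4.~A fixed point argument for all junctions at once;\\
5.~Removal of auxiliary boundary values by Green's identity.
\smallskip\\
In Step~3, reciprocity gives the first variation of the scattering matrix a large cokernel. A corrugation reduces this cokernel to one dimension, which is the reason for Step~5.

\subsection{Comments on notation}

We use cylindrical coordinates $(z,r,\theta)$. The \emph{harmonics} of a function are the numbers $|m|$ occurring in its expansion in $e^{im\theta}$. Brackets $(\cdot,\cdot)$ denote bilinear pairings. Parameters are fixed in the order
\begin{equation}\label{order}
 \lambda,\quad c,\quad R,\quad C_1,\quad \kappa_*,\quad \mbox{the special block},\quad p,\quad L,
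\end{equation}
the first two small and the others large. The constants $c,c_1,c_2,c_3,d_0,C_0$ are absolute. The constants $C,C_1,C_2,c'$ may depend on $R$. Constants implied by $\lesssim$ may also depend on the block. None of them depends on $p$ or $L$, and $C,c'$ change from line to line. Estimates involving a level $k$ are asserted for $k$ above a threshold depending on the block. In Section~\ref{Sec.global} this is ensured by the choice of $\kappa_*$ for the ordinary block, and by that of $p$ for the special one.

\section{Scattering in one block}\label{Sec.block}

\subsection{The blocks}

Let $R\ge20$. The \emph{ordinary block} is the domain
\[
 \{z<1,\ r<1\}\cup\{0<z<1,\ r<R+1\}\cup\{z>0,\ R<r<R+1\},
\]
with its three circular edges rounded off, within distance $1/10$, by fixed meridian profiles. Its two ends are the \emph{pipe}, with coordinate $x=-z-4$, and the \emph{channel}, with coordinate $x=z-11$. Both are straight for $x>-3$. Introduce coordinates $\tau$ and $\vt=(\theta,\theta')\in\mathbb T^2$ by
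\[
 (z-3,\ r-R-\tfrac12)=(\tfrac14+\tau)(\cos\theta',\sin\theta'),
\]
and let $\cT_d=\{\tau<d\}$. For a small function $\delta$ on $\mathbb T^2$, the \emph{ring} is the solid torus bounded by $S_\delta=\{\tau=\delta(\vt)\}$.

The block satisfies a Poincar\'e inequality uniformly in $R$. Fix $\lambda\in(0,1)$ below half of its constant. Let $e_\nu$ be real orthonormal Dirichlet eigenfunctions of the cross-section of an end, each with a single harmonic $|m|$, and with eigenvalues $\mu_\nu^2+\lambda$. The \emph{rates} $\mu_\nu$ are positive and
\begin{equation}\label{rates}
 \mu_\nu\ge|m|\ \mbox{ in the pipe},\qquad \mu_\nu\ge|m|/(R+1)\ \mbox{ in the channel}.
\end{equation}

Given $M_0\in\mathbb N$, push the wall $\{r=R+1,\ 6<z<7\}$ outwards through a continuous family of smooth domains of revolution, until the domain contains a large meridian disc far from the axis. Consider the exterior of $S_0$ in the harmonic $M_0$. The bottom of its spectrum moves continuously from above $\lambda$ to below $\lambda$, while the essential spectrum stays above $\lambda$. We stop when it equals $\lambda$. This gives the \emph{special block}, in which the exterior of $S_0$ has a Dirichlet eigenfunction $u_*$ with eigenvalue $\lambda$ and harmonic $M_0$.

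To restore invertibility, let $\cT'$ be the solid torus of meridian radius $1/4$ centred at $(z,r)=(5,R+\frac12)$, and fix a non-zero axisymmetric $0\le\chi\in C_0^\infty(\cT')$. Restrict to $\cT'$ all eigenfunctions with eigenvalue $\lambda$ of the special block, with and without the ring $\cT_0$. Choose a real basis $\varphi_l$ of their span, orthonormal in $L^2(\chi)$ and with single harmonics. Put $\psi_l=\chi\varphi_l$, multiplied by a small constant, and
\[
 \mathsf H=-\Delta-\lambda+\sum_l(\psi_l,\cdot)\,\psi_l .
\]
By unique continuation the added term is positive definite on both eigenspaces. Hence $\mathsf H:H^1_0\to H^{-1}$ is invertible in the block, and also outside $S_\delta$ for small $\delta$. We call the indices $l$ \emph{ports}. The ordinary block has none. Let $G$ be the inverse of $\mathsf H$ in the block without the ring.

\subsection{Inputs and outputs}

An \emph{input} is a real sequence $a\in\ell^2$ indexed by the modes of both ends and by the ports. A solution with input $a$ vanishes on the walls, satisfies $\mathsf Hu=\sum a_l\psi_l$, and has the form
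\[
 u=\sum_\nu(2\mu_\nu)^{-1/2}\big(a_\nu e^{\mu_\nu x}+(Ou)_\nu\,e^{-\mu_\nu x}\big)e_\nu
\]
in the ends. This formula and $(Ou)_l=(\psi_l,u)$ define the \emph{output} $Ou$. For infinitely many non-zero $a_\nu$, the first sum is used only where it converges.

Let $U_a$ be the solution in the block without the ring, and $u_a^\delta$ the solution outside $S_\delta$ vanishing on $S_\delta$. They are obtained by cutting off the incoming wave in $-3<x<-2$ and inverting $\mathsf H$. The maps from $a$ to the output, and to the restriction to the block truncated at $x=-\frac12$, are bounded. They depend smoothly on $\delta\in C^2$.

Normal derivatives on $S_\delta$ point out of the ring and are regarded as densities with respect to $d\vt$. Put $g_a=\partial_\nu u_a^\delta$. Green's formula gives
\begin{equation}\label{recip}
 \begin{gathered}
 (O(GF),a)=(F,U_a),\qquad (OU_a,b)=(a,OU_b),\\
 (Ou_a^\delta,b)=(OU_a,b)-(g_a,U_b|_{S_\delta}).
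 \end{gathered}
\end{equation}
Similarly, if $w$ has input zero and arbitrary values on $S_\delta$, and $v$ has input $b$, then
\begin{equation}\label{green}
 (Ow,b)=\int_{S_\delta}(w\,\partial_\nu v-v\,\partial_\nu w).
\end{equation}

\subsection{Propagation of smallness}

Let $w$ solve the Helmholtz equation in a connected region $D$ of the block and vanish on the wall. Let $E_1,E_2\subset D$ be open and bounded, at positive distance from the rest of the block. The three-ball inequality, which holds up to a smooth Dirichlet wall after flattening and reflection, gives $\|w\|_{E_2}\lesssim\|w\|_{E_1}^\alpha\|w\|_D^{1-\alpha}$ in $L^2$ norms, for some $\alpha>0$ (\emph{cf.}~\cite{ARRV}). Thus
\begin{equation}\label{three}
 \|w\|_{E_1}\lesssim e^{-k}\|w\|_D+P
 \quad\Longrightarrow\quad
 \|w\|_{E_2}\lesssim e^{-\alpha k}\|w\|_D+e^kP .
\end{equation}
If the sets are axisymmetric, have fixed meridian shapes, and all lie near $r=1$ or all near $r=R$, then $\alpha$ is absolute. Indeed, they are joined by chains of boundedly many balls in a uniformly smooth geometry, and the rotated chains are summed by H\"older's inequality.

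We also need to recover an input from the solution. Suppose $w=GF+U_b$, with $F$ supported near the ring, and let the modes of $b$ have rates at most $k$. Then
\begin{equation}\label{recover}
 |b|\lesssim e^{3k}\|w\|_{\Sigma},
\end{equation}
where $\Sigma$ consists of a shell around $\supp\chi$ and of the sections $-2<x<-1$ of those ends in which $b\ne0$. For the modes this is elementary. For the ports, pair $(-\Delta-\lambda)w=\sum(b_l-(Ow)_l)\psi_l$ with the functions $\varphi_l$, cut off in the shell. This bounds $b_l-(Ow)_l$, hence $w$ on $\supp\chi$, and hence $(Ow)_l$.

The next lemma carries smallness from $r=1$ to $r=R$ with an exponent independent of $R$. Here $\|w\|_I$ is the $L^2$ norm over $\{0<z<1,\ r\in I\}$.

\begin{Lemma}\label{Lem.slab}
There is $c_1>0$ with the following property. Let $w$ solve the Helmholtz equation in the part $r<R-2$ of the block, with Dirichlet conditions, no input from the pipe, $H^1$ norm $\lesssim1$, and harmonics at most $c_1k$. Let $P$ be the norm of its pipe outputs of rate at most $k$. Then
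\[
 \|w\|_{(R-6,R-5)}\lesssim e^{-c_1k}+e^{Ck}P .
\]
\end{Lemma}

\begin{proof}
By Caccioppoli's and Poincar\'e's inequalities, the $H^1$ norm of $w$ in $r<6$ is $\lesssim\|w\|_{(6,7)}$. In the section $1<x<2$ of the pipe, the norm of $w$ is therefore $\lesssim P+e^{-k}\|w\|_{(6,7)}$. By (\ref{three}), with an absolute $\alpha$,
\begin{equation}\label{slab1}
 \|w\|_{(4,5)}\lesssim e^{-\alpha k}\|w\|_{(6,7)}+e^kP .
\end{equation}
Expand $w$ in $e^{im\theta}\sin\pi jz$. The coefficients solve $(rf')'=r(\pi^2j^2-\lambda+m^2/r^2)f$. Let $\ell\ge c_1k$ and $5\le r\le R-4$. By Gronwall's lemma, the part $j\le\ell$ has norm $\lesssim e^{C_0\ell r}\|w\|_{(4,5)}$ on $(r,r+1)$. For the part $j>\ell$, the integral $H(r)$ of its square over $\theta$ and $z$ satisfies $(rH')'\ge8\ell^2rH$. The constants and $e^{2\ell r}$ are supersolutions of this inequality, so the maximum principle applies between a point of $(4,5)$ and $R-3$. Altogether,
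\begin{equation}\label{slab2}
 \|w\|_{(r,r+1)}\lesssim e^{C_0\ell r}\|w\|_{(4,5)}+e^{-\ell(R-4-r)} .
\end{equation}
Take $r=6$ and $\ell=c_2k$ with $6C_0c_2\le\alpha/2$. Then (\ref{slab1}) gives
\[
 \|w\|_{(4,5)}\lesssim e^{-c_2kR/2}+e^kP .
\]
Now use (\ref{slab2}) with $r=R-6$ and $\ell=c_1k$, where $C_0c_1\le c_2/4$.
\end{proof}

\subsection{Runge approximation}

By analytic regularity up to the boundary \cite{MN}, there are absolute constants $d_0\in(0,\frac1{10})$ and $C_0$ such that the Helmholtz solution in $\cT_0$ with boundary value $e^{i(m\theta+m'\theta')}$ continues to $\cT_{2d_0}$, where
\begin{equation}\label{cont}
 |U|\lesssim\exp\big(C_0(|m|/R+|m'|)\big).
\end{equation}
The constants are absolute because the geometry is uniformly analytic in the variable $R\theta$.

\begin{Definition}\label{Def}
A \emph{passage of level $k$} is of one of two types.
\begin{itemize}
\item \emph{Outward}: the pipe is upstream and the channel is downstream. Put $k'=ck/3$ and $q=1$. The space $\cB$ is spanned by the channel modes with $\mu\le3k'$ and $|m|>ck$. The space $\cZ$ is spanned by those with $\mu\le3k'$ and $|m|\le ck$, and by the ports.
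\item \emph{Inward}: the channel is upstream and the pipe is downstream. Put $k'=cRk/6$, $M=\lceil cRk\rceil$ and $q=\cos M\theta$. The space $\cB$ is spanned by the pipe modes with $\mu\le3k'$ and by the ports, and $\cZ=\{0\}$.
\end{itemize}
An input is \emph{slow} if it consists of upstream modes with $\mu\le k$.
\end{Definition}

By (\ref{rates}), the harmonics of $\cB$ lie in $(ck,(R+1)ck]$ in the outward case and in $[0,M/2]$ in the inward case. Orthogonal projections are denoted by $\Pi$.

\begin{Proposition}\label{Prop.Runge}
There is $c_3>0$ such that the following holds for all small $c$. Let $y\in\cZ$, and let $U$ be a Helmholtz solution in $\cT_{2d_0}$, with harmonics at most $ck$ in the outward case. Put $X=\|U\|_{\cT_{2d_0}}+|y|$. Then there is a slow input $a$, depending linearly on $(U,y)$ and containing only harmonics present in $U$ or $y$, such that
\[
 \|U_a-U\|_{\cT_{d_0}}+|\Pi_\cZ OU_a-y|\le e^{-c_3k}X,\qquad |a|\le e^{Ck}X .
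\]
\end{Proposition}

\begin{proof}
In the outward case restrict all spaces to harmonics at most $ck$, where $c\le c_1$. Define $Ta=(U_a|_{\cT_{d_0}},\Pi_\cZ OU_a)$ on slow inputs. Let $\Phi=(F,b)$ have norm one, and put $w=GF+U_b$. By (\ref{recip}), $T^*\Phi$ consists of the upstream outputs of $w$ of rate at most $k$. Write $P=|T^*\Phi|$.

In the inward case, $w$ has norm $\lesssim e^{-k}+P$ in the section $1<x<2$ of the channel. In the outward case Lemma~\ref{Lem.slab} applies. In both cases, (\ref{three}) shows that $w$ has norm $\lesssim e^{-3c_3k}+e^{Ck}P$, with an absolute $c_3$, on $\cT_{2d_0}\setminus\cT_{4d_0/3}$ and on the set $\Sigma$ of (\ref{recover}). Cutting off $U$ in this shell and integrating by parts bounds $(F,U)$, and (\ref{recover}) bounds $b$. For $3c\le c_3$ we obtain
\[
 |(F,U)+(b,y)|\le\eps_1|\Phi|+B\,|T^*\Phi|,\qquad \eps_1=\tfrac12e^{-c_3k}X,\quad B=e^{Ck}X .
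\]
Apply this to $\Phi=(TT^*+\eps_1^2/B^2)^{-1}(U,y)$. It follows that $a=T^*\Phi$ satisfies $|a|\le\sqrt2B$ and $|Ta-(U,y)|\le\sqrt2\eps_1$. The construction is linear and commutes with rotations.
\end{proof}

We now fix $c$, small enough also that $(4C_0+1)c\le c_3/2$.

\section{Deformed rings}\label{Sec.ring}

\subsection{Boundary operators}

For functions on $\mathbb T^2$ and a weight $w$ on $\Int^2\ni\xi=(m,m')$, put $\|f\|_w=\sum w(\xi)|\hat f(\xi)|$ and $\|f\|=\|f\|_1$. The $L^2$ norm is denoted by $\|f\|_2$. We write $\|\cdot\|_{(\rho)}$ for the norm with weight $\langle\xi\rangle^{10}e^{\rho|\xi|}$, which defines a Banach algebra.

Let $\rho$ and $\|\delta\|_{(\rho)}$ be below small constants depending on $R$. In the coordinates $\sigma=\tau-\delta(\vt)$ and $\vt$, the coefficients of the Helmholtz equation are holomorphic in $\sigma$ near $0$, with uniformly bounded norms $\|\cdot\|_{e^{\rho|\xi|}}$.

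Let $\Li$ and $\Le$ be the Dirichlet-to-Neumann maps of the two sides of $S_\delta$, with the signs that make their principal symbols positive. The exterior one refers to $\mathsf H$ with zero input. Let $\cS g$ be the trace of $G$ applied to the single layer of density $g$. The three operators are symmetric, and
\begin{equation}\label{jump}
 g_a=(\Li+\Le)\,U_a|_{S_\delta},\qquad U_a|_{S_\delta}=\cS g_a .
\end{equation}

\begin{Lemma}\label{Lem.decay}
With $\beta=c'\rho$, the Fourier matrix of each of these operators satisfies
\[
 |T(\xi',\xi)|\lesssim\langle\xi\rangle\langle\xi'\rangle e^{-4\beta|\xi-\xi'|}.
\]
\end{Lemma}

\begin{proof}
We use a Combes--Thomas argument. Let $u$ be the solution with datum $e^{i\xi\cdot\vt}$, so that $\|u\|_{H^1}\lesssim\langle\xi\rangle$. Let $\chi_0(\sigma)$ be a fixed cut-off equal to $1$ near $0$. Consider the Fourier multiplier
\[
 \omega(\sigma,\xi')=8\beta\,\chi_0(\sigma)\min\{|\xi'-\xi|,|\xi'|,n\},
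\]
where $n$ will tend to infinity. The function $(e^{2\omega}-1)u$ is supported in the collar, and its $\xi$-th coefficient vanishes. In the Dirichlet problems it also vanishes on $\sigma=0$. It is therefore a test function which does not see the datum, and the Helmholtz form $\mathfrak a$ of the collar satisfies $\mathfrak a(u,e^{2\omega}u)=\mathfrak a(u,u)$.

The inequality $e^{8c's}-1\le8c'(e^s-1)$ shows that conjugation by $e^\omega$ changes multiplication by a coefficient by $O(c')$ in operator norm. Moreover $|\partial_\sigma\omega|\le Cc'|\xi'|$. For small $c'$, the function $v=e^\omega u$ thus satisfies $\|\nabla v\|^2\le C\|v\|^2+C\|u\|_{H^1}^2$. The term $\|v\|^2$ is absorbed for large $|\xi'|$, and $\omega$ is bounded for the remaining $\xi'$. Hence $\|v\|_{H^1}\lesssim\langle\xi\rangle$.

The trace theorem, or the weak definition of the normal derivative, now gives the bound with the exponent $8\beta\min\{|\xi'-\xi|,|\xi'|\}$. By symmetry we may assume $|\xi'|\ge|\xi|$, and then $|\xi'|\ge|\xi-\xi'|/2$.
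\end{proof}

\begin{Lemma}\label{Lem.transfer}
Let $\log w$ have Lipschitz constant at most $2\beta$, with $w\ge1$, and let $\|\eta\|_{(\rho)}\le\beta^2/C$. The interior solution with value $f$ on $S_\delta$ continues to $|\sigma|<\beta^2/C$, and its trace on $S_{\delta+\eta}$ satisfies
\[
 \|Tf\|_w\le\beta^{-C}\|f\|_{w\exp(\beta^2|\xi|)},
\]
provided the right-hand side is finite. Any solution whose Cauchy data have finite norm $\|\cdot\|_{\exp(\beta^2|\xi|)}$ continues in the same way. Its $C^l$ norms there are at most $\beta^{-C_l}$ times that norm.
\end{Lemma}

\begin{proof}
Lemma~\ref{Lem.decay}, applied to $\Li$, bounds the Cauchy data with the weight $w\exp(\beta^2|\xi|/2)$. Write the equation as a first-order system in $\sigma$. On the scale of norms $\|\cdot\|_{we^{t|\xi|}}$, $0\le t\le\beta^2$, the coefficients are bounded operators, and $\partial_\vt$ has norm at most $1/(t-t')$ from level $t$ to level $t'$. Ovsyannikov's theorem \cite[\S17]{Treves} gives a solution which is holomorphic and bounded for $|\sigma|<\beta^2/C$. By uniqueness for the Cauchy problem, it continues the given one. Substitute $\sigma=\eta(\vt)$ in its Taylor series. The $C^l$ bounds follow by interior regularity.
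\end{proof}

\subsection{Incoming and adjoint waves}

Let $Q$ be large, let $\kappa_0\ge\kappa_*$, and put
\[
 \kappa_j=Q^j\kappa_0,\qquad \rho_j=\kappa_j^{-3/4},\qquad \beta_j=c'\rho_j\qquad(j\ge0).
\]
Let $\rho_{-1}$ and $\beta_{-1}$ be small constants depending on $R$. We consider a \emph{generation} $n\ge0$, write $\kappa=\kappa_n$, and assume that
\begin{equation}\label{hyp}
 \begin{gathered}
 \delta=\delta_0+\dots+\delta_{n-1},\qquad \|\delta_j\|_{(\rho_j)}\le\kappa_j^{-2},\\
 C^{-1}\max\{\kappa^{1/3},\kappa Q^{-1/2}\}\le k\le C\kappa ,
 \end{gathered}
\end{equation}
with $\delta$ small enough for the exterior problem to be solvable. A quantity is \emph{negligible} if it is $\lesssim\exp(-c'\rho_{n-1}k)$. Since
\begin{equation}\label{negl}
 \rho_{n-1}k\ge c'\kappa^{1/4}\min\{\kappa^{1/12},Q^{1/4}\},
\end{equation}
factors $\exp(C\log^2\kappa)$ do not affect this notion. Put $\tn f=\|f\|_{\exp(\beta_n^2|\xi|)}$.

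\begin{Proposition}\label{Prop.waves}
Consider a passage of level $k$ and the surface $S_\delta$.
\begin{enumerate}
\item[(i)] For $b\in\cB$ one has $|b|\le e^{Ck}\|g_b\|_2$ and $\tn{g_b}+\tn{U_b|_{S_\delta}}\le\kappa^C\|g_b\|_2$. Up to errors whose norm $\tn\cdot$ is negligible relative to $\|g_b\|_2$, both functions have spectrum in the set $E$ of all $|\xi|\le C_2k$ with
\[
 ck/2\le|m|\le(R+2)ck\ \mbox{ (outward)},\qquad |m|\le2M/3\ \mbox{ (inward)}.
\]
\item[(ii)] For $y\in\cZ$ with $|y|\le\kappa$ there is a slow input $a=a(\delta,y)$, depending continuously on $(\delta,y)$, such that $|a|\le e^{Ck}$, $\Pi_\cB OU_a=0$, and both $\tn{g_a-q}$ and $|\Pi_\cZ OU_a-y|$ are negligible.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write $S^j=S_{\delta_0+\dots+\delta_{j-1}}$. Let $T_j$ map the trace on $S^j$ of an interior solution to its trace on $S^{j+1}$. Lemma~\ref{Lem.transfer}, with $\rho=\rho_j$, applies to $T_j$ and to $T_j^{-1}$. All the sets of frequencies below lie in a disc of radius $Ck$. On them, the loss in that lemma is at most $\Gamma_j=\beta_j^{-C}\exp(Ck\beta_j^2)$. Note that $n\le C\log\kappa$ and $\beta_{j+1}\le\beta_j/4$.

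(i) Let $f_j=U_b|_{S^j}$. By (\ref{recover}) and propagation of smallness from the ring, $\|f_0\|\ge e^{-Ck}|b|$. By interior analyticity, $|\hat f_0(\xi)|\lesssim|b|e^{-c'|\xi|}$. Hence the inequality
\begin{equation}\label{ind}
 \|f_j\|_{\exp(\beta_{j-1}\dist(\cdot,E_j))}\le2\|f_j\|
\end{equation}
holds for $j=0$, where $E_0$ is the set of $|\xi|\le Ck$ for which $|m|$ lies in the range of harmonics of $\cB$.

Assume (\ref{ind}) for some $j<n$, and write $D=\dist(\cdot,E_j)$. Lemma~\ref{Lem.transfer} and the Cauchy--Schwarz inequality give
\begin{gather*}
 \|f_{j+1}\|_{\exp(2\beta_jD)}\le2\Gamma_j\|f_j\|,\\
 \|f_j\|\le\Gamma_j\|f_{j+1}\|_{\exp(\beta_jD)}\le\Gamma_j\big(2\Gamma_j\|f_j\|\,\|f_{j+1}\|\big)^{1/2}.
\end{gather*}
So $\|f_j\|\le2\Gamma_j^3\|f_{j+1}\|$ and $\|f_{j+1}\|_{\exp(2\beta_jD)}\le4\Gamma_j^4\|f_{j+1}\|$. This proves (\ref{ind}) for $j+1$, with $E_{j+1}$ the neighbourhood of $E_j$ of radius $\beta_j^{-1}\log(4\Gamma_j^4)$. The sum of these radii is at most
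\[
 C\sum_{j<n}\big(\beta_j^{-1}\log\beta_j^{-1}+k\beta_j\big)\le ck/4 ,
\]
because $\kappa_*$ and $Q$ are large. Also $\|f_n\|\ge e^{-Ck}|b|$. Finally, (\ref{ind}) and (\ref{jump}) give $\|f_n\|\le\kappa^C\|f_n\|_2\le\kappa^C\|g_b\|_2$. The assertions now follow from (\ref{ind}) and Lemma~\ref{Lem.decay}.

(ii) Let $F_n$ be the $ck/2$-neighbourhood of the spectrum of $q$, and $f_n=\Pi_{F_n}\cS q$. By Lemma~\ref{Lem.decay}, $f_n-\cS q$ is negligible with the weight $\exp(2\beta_n^2|\xi|)$. For $j=n-1,\dots,0$, let $F_j$ be the neighbourhood of $F_{j+1}$ of radius
\[
 \Delta_j=Ck\beta_j+\frac{ck}{8}\,\frac{\beta_{n-1}}{\beta_j},
\]
and split $T_j^{-1}f_{j+1}=f_j+r_j$, with $f_j$ the part whose spectrum lies in $F_j$. Then $\sum\Delta_j\le ck/2$. Lemma~\ref{Lem.transfer}, with $w=\exp(\beta_j\dist(\cdot,F_{j+1}))$, gives
\[
 \|f_j\|\le\Gamma_j\|f_{j+1}\|,\qquad
 \|r_j\|_{\exp(4\beta_j^2|\xi|)}\le\Gamma_j\,e^{Ck\beta_j^2-\beta_j\Delta_j/2}\|f_{j+1}\| .
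\]
We have
\[
 f_n-T_{n-1}\cdots T_0f_0=\sum_jT_{n-1}\cdots T_jr_j .
\]
With the weight $\exp(2\beta_n^2|\xi|)$, the $j$-th term has norm at most $\exp(C\log^2\kappa+Ck\beta_j^2-\beta_j\Delta_j/2)$, where $C$ does not depend on the constant in $\Delta_j$. Taking that constant large makes the sum negligible.

The polynomial $f_0$ has spectrum within $ck$ of that of $q$, and $\|f_0\|\le e^{ck/2}$. By (\ref{cont}), the interior solution $U$ with value $f_0$ on $S_0$ has norm at most $e^{(4C_0+1)ck}$ on $\cT_{2d_0}$. Let $a$ be given by Proposition~\ref{Prop.Runge}. Then $U_a-U$ is exponentially small in a fixed complex neighbourhood of $S_0$. Hence $U_a|_{S_\delta}-\cS q$ is negligible with the weight $\exp(2\beta_n^2|\xi|)$, and (\ref{jump}) gives the estimate of $g_a-q$. The harmonics of $a$ are disjoint from those of $\cB$, so $\Pi_\cB OU_a=0$. Every step is continuous in $(\delta,y)$.
\end{proof}

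\section{Control of the outputs}\label{Sec.control}

We keep the assumptions (\ref{hyp}) and suppose that $\delta$ stays in a fixed bounded subset of $C^\infty$. The generation consists either of one passage, or of one inward and one outward passage, with levels $k_{\rm in}$ and $k_{\rm out}$. In the second case ``negligible'' refers to the smaller level, and we call the generation \emph{resonant} if
\begin{equation}\label{res}
 1/(4R)\le k_{\rm in}/k_{\rm out}\le4 .
\end{equation}
Put
\begin{gather*}
 N=\lceil C_1\kappa\rceil,\qquad \eps=\eps_n=\exp(-10N\rho_n),\\
 \zeta_{1,2}=N(1,\pm1),\qquad \Theta=\cos(\zeta_1\cdot\vt)+\cos(\zeta_2\cdot\vt).
\end{gather*}
By (\ref{negl}), negligible quantities are smaller than $\eps^{10}$. A \emph{control} is a pair $(\phi,t)$, where $\phi$ is a real trigonometric polynomial with spectrum in $|\xi|\le3N$, and $t\in\Real$. We require $t=0$ unless the generation is resonant. Controls carry the norm of $L^2\oplus\Real$. On $\cB$ we use the norm $|y|_*=\sup_b(y,b)/\|g_b\|_2$.

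\begin{Proposition}\label{Prop.control}
There is a linear map $\cL$ from the controls onto the direct sum of the spaces $\cB$ of the generation. It depends continuously on $\delta$, its least-norm right inverse $\cL^+$ has norm at most $\kappa^C\eps^{-1}$, and it has the following property. Let
\[
 \eta=\eps\Theta+\phi+\eta',\qquad |(\phi,t)|\le\eps^{3/2},\qquad \|\eta'\|_{C^{10}}\le\eps^{10}.
\]
For each passage, let $\tilde u$ be the solution outside $S_{\delta+\eta}$ with input $a(\delta,y)$, whose value on $S_{\delta+\eta}$ is $0$ (outward) or $\eps t$ (inward). Then
\begin{equation}\label{control}
 \begin{gathered}
 |\Pi_\cB O\tilde u-\cL(\phi,t)|_*\le\kappa^C\eps^3,\qquad |\Pi_\cZ O\tilde u-y|\lesssim1,\\
 \Big|\int\partial_\nu\tilde u-\int q\Big|\le\eps^{1/2}.
 \end{gathered}
\end{equation}
\end{Proposition}

\begin{proof}
\emph{The expansion.} Let $u=u_a^\delta$ and $v=u_b^\delta$, where $b\in\cB$ and $g=g_b$ has $\|g\|_2=1$. By Lemma~\ref{Lem.transfer} and Proposition~\ref{Prop.waves}, both continue across $S_\delta$ to distance $\kappa^{-C}$, with $C^l$ norms at most $\kappa^{C_l}$. On $S_\delta$ we have $\partial_\sigma u=Jg_a$ and $\partial_\sigma v=Jg$, where $J$ is a positive function determined by $\delta$.

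The difference $\tilde u-u$ has input zero, and its values on $S'=S_{\delta+\eta}$ are $O(\kappa^C\eps)$ in $C^2$. Together with (\ref{recip}), this gives the last two estimates in (\ref{control}). For $t=0$, formula (\ref{green}) yields
\[
 (O\tilde u-Ou,b)=-\int_{S'}u\,\partial_\nu v-(v|_{S'},\Le'\,u|_{S'}).
\]
Here $\Le'$ belongs to $S'$ and differs from $\Le$ by $O(\|\eta\|_{C^2})$ as a map $H^{1/2}\to H^{-1/2}$. Put $\Lambda=J\Le J$. The last term is then $(\eta g_a,\Lambda\eta g)+O(\kappa^C\eps^3)$.

The first integral is the signed integral of $\nabla u\cdot\nabla v-\lambda uv$ between $S_\delta$ and $S'$. Expand it in $\sigma$, and use the equation to express second $\sigma$-derivatives. The coefficient of $\eta^2$ is a symmetric bilinear differential expression of total order one in $(g_a,g)$. Any such expression has the form $\cD^*(g_ag)$, with $\cD$ a first-order operator. Thus, for general $t$,
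\begin{multline}\label{expansion}
 (O\tilde u,b)=-(g_a,U_b)-\int(J\eta+\cD\eta^2)\,g_ag-(\eta g_a,\Lambda\eta g)\\
 +\eps t\int g+O(\kappa^C\eps^3),
\end{multline}
where the term with $t$ is present only for the inward passage. The Fourier coefficients of $J$ and of the coefficients of $\cD$ decay like $\exp(-c'\rho_{n-1}|\xi|)$.

By Proposition~\ref{Prop.waves} we may replace $g_a$ by $q$, and $g$ and $U_b$ by their parts with spectrum in $E$. Take $C_1$ so large that $N\ge10(C_2k+M)$ for the passages of the generation. The set $E$ is at distance at least $c'k$ from the spectrum of $q$. Hence the spectrum of $qg$ is $c'k$ away from those of $\Theta$ and $\Theta^2$, and the spectrum of $\Theta q$ is $c'k$ away from that of $\Theta g$. By Lemma~\ref{Lem.decay}, all terms of (\ref{expansion}) that involve neither $\phi$, $t$ nor $\eta'$ are negligible. Terms quadratic in $\phi$, or containing $\eta'$, are $O(\kappa^C\eps^3)$. The first estimate in (\ref{control}) therefore holds with
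\begin{align*}
 (\cL(\phi,t),b)&=-\int\phi\,\Psi(q,g_b)+\eps t\int g_b,\\
 \Psi(q,g)&=Jqg+2\eps\Theta\,\cD^*(qg)+\eps\big(q\,\Lambda(\Theta g)+g\,\Lambda(\Theta q)\big),
\end{align*}
with the same convention on $t$.

\emph{The adjoint.} It remains to bound $\cL^*$ from below. Let $g$ and $h$ be the functions $g_b$ of the outward and the inward passage, one of them being zero if that passage is absent. Normalize $\|g\|_2+\|h\|_2=1$. From now on $q=\cos M\theta$. Up to negligible errors, we may assume that $g$ and $h$ have spectra in their sets $E$, and that $\Psi=\Psi(1,g)+\Psi(q,h)$ has spectrum in $|\xi|\le3N$. We must show that
\begin{equation}\label{lower}
 1\le\kappa^C\eps^{-1}\Big(\|\Psi\|_2+\eps\Big|\int h\Big|\Big),
\end{equation}
and that the last term can be omitted if the generation is not resonant.

With $F=g+qh$ we have
\begin{align*}
 \Psi&=JF+2\eps\Theta\,\cD^*F+\eps\big(\Lambda(\Theta F)+F\Lambda\Theta\big)-\eps W,\\
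 W&=\Lambda(\Theta qh)-q\Lambda(\Theta h)-h\Lambda(\Theta q)+qh\,\Lambda\Theta .
\end{align*}
Up to negligible errors, $JF$ has spectrum in $|\xi|\le N/2$ and the other terms have spectrum outside this disc. So, up to errors $\eps^8$,
\begin{equation}\label{FW}
 \|F\|_2\le C\|\Psi\|_2,\qquad \|W\|_2\le\kappa^C\eps^{-1}\|\Psi\|_2 .
\end{equation}

The operator $\Lambda$ is a classical pseudodifferential operator of order one, uniformly in $\delta$. Its principal symbol is the square root of a positive quadratic form in $\xi\in\Real^2$. The Hessian of this symbol at $\zeta$ is $e(\vt,\zeta)\,\zeta^\perp\otimes\zeta^\perp$, where $e$ is even in $\zeta$ and $e\ge c'|\zeta|^{-3}$. If $\mathsf s$ is the full symbol, the contribution to $W$ of frequencies $\zeta$ of $\Theta$, $\xi$ of $q$ and $\xi'$ of $h$ is multiplied by
\[
 \mathsf s(\vt,\zeta+\xi+\xi')-\mathsf s(\vt,\zeta+\xi)-\mathsf s(\vt,\zeta+\xi')+\mathsf s(\vt,\zeta).
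\]
By Taylor's formula, this equals $e(\vt,\zeta)(\zeta^\perp\cdot\xi)(\zeta^\perp\cdot\xi')$ plus a remainder. The remainder and its first three $\vt$-derivatives are at most $CM|\xi'|\kappa N^{-2}$, because the lower-order symbol contributes only $\lesssim M|\xi'|N^{-2}$. Expanding the remainder in a Fourier series in $\vt$, we get
\begin{multline*}
 W=-\sum_{j=1,2}e(\vt,\zeta_j)\cos(\zeta_j\cdot\vt)\,(\zeta_j^\perp\cdot\nabla q)(\zeta_j^\perp\cdot\nabla h)+W',\\
 \|W'\|_2\le\frac{CM\kappa}{N^2}\|\nabla h\|_2 .
\end{multline*}
The harmonics of $h$ are smaller than $M$, and its frequencies are much smaller than $N$. Hence multiplication of a derivative of $h$ by $\cos(\zeta_j\cdot\vt)\sin M\theta$ exactly halves its $L^2$ norm. The two terms of the sum are orthogonal up to a relative error $O(N^{-1})$, since $e$ is smooth. Also $|\zeta_j^\perp\cdot\nabla q|=NM|\sin M\theta|$, and $\zeta_1^\perp$, $\zeta_2^\perp$ are orthogonal. The sum thus has norm at least $c'MN^{-1}\|\nabla h\|_2$. We fix $C_1$ so large that $W'$ is absorbed. Then
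\begin{equation}\label{gradh}
 \|\nabla h\|_2\le CNM^{-1}\|W\|_2 .
\end{equation}

Since $g=F-qh$, the estimates (\ref{FW}) and (\ref{gradh}) prove (\ref{lower}). If the generation is not resonant, then $M$ is not a harmonic of $g$, by (\ref{res}) and Proposition~\ref{Prop.waves}.(i). In that case $\hat h(0)=2\hat F(M,0)$, and the last term of (\ref{lower}) is not needed.
\end{proof}

\section{The waveguide}\label{Sec.global}

\subsection{Levels and generations}

Let $p$ be a large even integer. Place blocks $i\in\Int$ along the axis. For even $i$ the pipe is on the left, and for odd $i$ the block is reflected so that the pipe is on the right. Block $i$ is special if $2p$ divides $i$, and ordinary otherwise. Join adjacent ends so that their sections $x=0$ are at distance $L$. For large $L$ this gives a smooth periodic domain of revolution. From each block we shall remove a ring, whose shape depends only on the \emph{position} $i\bmod2p$.

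Each block $i\ne0$ is traversed away from block $0$. Let $i^+$ denote the next index in this direction. The passage is inward for odd $i>0$ and for even $i<0$, and outward otherwise. Define the levels by
\[
 k_0=k_1=\kappa_*,\qquad k_{-1}=\kappa_*/\sqrt R,\qquad k_{i^+}=k_i'\quad(i\ne0),
\]
with $k'$ from Definition~\ref{Def}. Two steps multiply the level by $K=c^2R/18$, which is large. Thus $k_i$ is comparable to $\kappa_*K^{|i|/2}$, with constants depending on $R$. Put $Q=K^p$.

Let $i^*$ be the index with $i^*\equiv i\pmod{2p}$ and $-p<i+i^*\le p$. The sets $\{i,i^*\}$ are the generations, and we put $\kappa=\kappa_*K^{\max(|i|,|i^*|)/2}$. At a fixed position these numbers form a sequence $\kappa_n=Q^n\kappa_0$. If $i\ne i^*$, the two indices have opposite signs, so the passages have opposite types. Their moduli are then at least $p/2$ and differ by at most $p$. This gives the bounds on $k$ in (\ref{hyp}). At the special position, generation $0$ is $\{0\}$, and all later levels tend to infinity with $p$.

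\begin{Lemma}\label{Lem.res}
For large $R$, the resonant generations are exactly $\{pl-1,-pl-1\}$, $l\ge1$. The inward passage is the one with index $pl-1$.
\end{Lemma}

\begin{proof}
At an odd position, the indices are $1+2j$ (inward) and $-1-2j'$ (outward). Since $p$ is even and divides $1+j+j'$, the difference $j-j'$ is odd. Here $k_{\rm in}/k_{\rm out}=\sqrt R\,K^{j-j'}$, which satisfies (\ref{res}) exactly when $j-j'=-1$. At an even position, the indices are $2+2j$ (outward) and $-2-2j'$ (inward), and $j'-j$ is even. Here $k_{\rm in}/k_{\rm out}=2R^{-3/2}K^{j'-j}$, which never satisfies (\ref{res}).
\end{proof}

\subsection{The central block}

Choose $M_0>3(R+1)\kappa_*$ in the definition of the special block. Let $\cB_0$ be spanned by the ports, the channel modes with $\mu\le3k_1$ and the pipe modes with $\mu\le3k_{-1}$. The eigenfunction $u_*$ is the solution outside $S_0$ with the port input $a_0=((\psi_l,u_*))_l\ne0$. By (\ref{rates}), $\Pi_{\cB_0}Ou_*=a_0$.

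The derivative of $\delta\mapsto\Pi_{\cB_0}Ou_{a_0}^\delta$ at $\delta=0$ is the map $\cL_0$ given by
\[
 (\cL_0\eta,b)=-\int\eta\,Jg_{a_0}g_b ,
\]
as in (\ref{expansion}). The function $g_{a_0}$ is analytic and non-zero. The map $b\mapsto g_b$ is injective, by (\ref{jump}), unique continuation and (\ref{recover}). Hence $\cL_0$ is a bijection from some finite-dimensional space $\mathcal P_0$ of real trigonometric polynomials onto $\cB_0$. This space does not depend on $p$ or $L$. Let $\bar\eps$ be the number $\eps_1$ of the special position. It tends to zero as $p\to\infty$.

\subsection{The fixed point}

Define amplitudes by $A_0=1$, $A_{\pm1}=e^{-2Lk_{\pm1}}$ and $A_{i^+}=A_i\,e^{-2Lk_{i^+}}$. The unknowns are:
\begin{itemize}
\item a polynomial $\phi_0\in\mathcal P_0$ with $\|\phi_0\|_2\le\bar\eps^{1/2}$;
\item for every other generation, a control with $|(\phi,t)|\le\eps^{3/2}$;
\item for every $i\ne0$, a vector $y_i\in\cZ$ with $|y_i|\le\kappa$;
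\item for every $i$, an input $z_i\in\ell^2$ without port components, with $|z_i|\le e^{-\sqrt Lk_i}$.
\end{itemize}
They range over a closed convex subset of a Fr\'echet space with the product topology.

At each position put $\delta_n=\eps_n\Theta+\phi$, except that $\delta_0=\phi_0$ at the special position. The ring is bounded by the graph of $\sum_n\delta_n$. This series converges in $C^\infty$, uniformly in the unknowns. The bounds on $\delta_j$ in (\ref{hyp}) hold because $e^{3N\rho_n}\eps_n=\eps_n^{7/10}$. The sum of the generations after the $n$-th is at most $\eps_n^{10}$ in $C^{10}$, except in the case of the central generation, where it is $\lesssim\bar\eps^{3/4}$.

For $i\ne0$, let $a_i$ be the input of Proposition~\ref{Prop.waves}.(ii), built from $y_i$ and the earlier generations at its position. Let $u_i$ be the solution outside the full ring with input $a_i+z_i$. Its value on the ring is $t_i:=\eps t$ for the inward passage of a resonant generation, and $t_i:=0$ otherwise. Define $u_0$ in the same way from $a_0+z_0$, with $t_0=0$. Then $|a_i|+|Ou_i|\lesssim e^{Ck_i}$.

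Let $e^{\pm L\mu}$ act diagonally on modes. The functions $A_iu_i$ glue to one Helmholtz solution if two conditions hold. First, in each connecting end the input of either block is $e^{-L\mu}$ times the output of the other, amplitudes included. Secondly, port inputs equal port outputs. We split these conditions in two groups.

\smallskip
(a) For $i\ne0$,
\[
 \Pi_{\cB\oplus\cZ}Ou_i=Y_i:=(A_{i^+}/A_i)\,e^{L\mu}a_{i^+},
\]
with zero port components. Likewise $\Pi_{\cB_0}Ou_0=Y_0$, where $Y_0$ has the components $A_{\pm1}e^{L\mu}a_{\pm1}$ in the two ends and $a_0$ in the ports.

(b) $z_i=Z_i$, where $Z_i$ is defined in the end shared with a neighbour $j$ as $(A_j/A_i)e^{-L\mu}Ou_j$. If $j$ is upstream of $i$, only the modes with $\mu>3k_i$ are kept.
\smallskip

The input $a_{i^+}$ has rates at most $k_{i^+}$, and neighbouring levels are comparable. Therefore
\begin{equation}\label{small}
 |Y_i|\ \ (i\ne0),\quad |Y_0-a_0|,\quad |Z_i|\ \lesssim\ e^{-(c'L-C)k_i}.
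\end{equation}
Consider the map
\begin{align*}
 \phi_0&\mapsto\phi_0-\cL_0^{-1}(\Pi_{\cB_0}Ou_0-Y_0),&
 y_i&\mapsto y_i-\Pi_\cZ(Ou_i-Y_i),\\
 (\phi,t)&\mapsto\cL^+\big(\cL(\phi,t)-\Pi_\cB(Ou_i-Y_i)\big),&
 z_i&\mapsto Z_i ,
\end{align*}
where in the third formula $i$ runs over the generation. It is continuous. We check that it preserves the bounds on the unknowns.

By Proposition~\ref{Prop.waves}.(i), $|y|_*\le e^{Ck_i}|y|$. Since $k_i\ge\kappa^{1/3}/C$, the contributions of $z_i$ and $Y_i$ are smaller than $\eps^3$ for large $L$. By Proposition~\ref{Prop.control}, the new control has norm at most $\kappa^C\eps^2\le\eps^{3/2}$, and the new $y_i$ is $\lesssim1$, so at most $\kappa$. By Taylor's formula, the new $\phi_0$ is $\lesssim\bar\eps+\bar\eps^{3/4}+e^{-\sqrt L}$. This is at most $\bar\eps^{1/2}$ when $p$, and then $L$, are large. The bound on $Z_i$ is (\ref{small}).

The operator $e^{-L\mu}$ is compact, and all the other components are finite-dimensional. The image of the map is thus relatively compact, and the Schauder--Tychonoff theorem gives a fixed point. There (a) and (b) hold.

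Let $\Omega$ be the resulting periodic waveguide and $u$ the glued function. It solves $-\Delta u=\lambda u$ in $\Omega$, and it is non-zero because its port outputs in block $0$ equal $a_0$. It equals the constant $A_it_i$ on the $i$-th ring and vanishes on the rest of $\partial\Omega$. Its $L^2$ norm over block $i$ and the end downstream of it is $\lesssim A_ie^{Ck_i}+A_{i^+}e^{Ck_{i^+}}$, times a constant depending on $L$. By elliptic regularity, $u$ is smooth up to the boundary and decays double exponentially together with its gradient.

\subsection{Removal of the boundary values}

It remains to show that all $t_i$ vanish. By Lemma~\ref{Lem.res}, $t_i=0$ unless $i=pl-1$ with $l\ge1$. Let $I_i=\int\partial_\nu u_i$, taken over the $i$-th ring. By (\ref{control}), $|I_i|\lesssim1$ for all $i$, and $I_i\ge1$ for outward passages.

Apply Green's identity in $\Omega$ to $u$ and to its translate by $l$ periods:
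\[
 \sum_{i\in\Int}A_iA_{i-2pl}\,\big(t_iI_{i-2pl}-I_i\,t_{i-2pl}\big)=0 .
\]
Only indices $i\equiv-1\pmod p$ contribute. The term $i=pl-1$ equals
\[
 A_{pl-1}A_{-pl-1}\,t_{pl-1}I_{-pl-1},
\]
and the passage $-pl-1$ is outward. For $i\neq0$, the number $-\log A_i$ is comparable to $L\kappa_*K^{|i|/2}$, with constants depending only on $R$. The coefficient $A_{pl-1}A_{-pl-1}$ is therefore at least $\exp(-CL\kappa_*K^{pl/2})$.

For every other contributing index, $j=\max\{|i|,|i-2pl|\}$ is at least $pl+p-1$. Its coefficient is at most $\exp(-c'L\kappa_*K^{j/2})$. For large $p$ and $L$ we conclude that
\[
 |t_{pl-1}|\le\tfrac12\sup_i|t_i|\qquad\mbox{for all }l\ge1 .
\]
The supremum is finite, so it is zero. Hence $u\in H^1_0(\Omega)$, and Theorem~\ref{Thm} is proved.\hfill$\square$

\end{document}
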